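# On the critical value of the one-dimensional long-range contact process

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\lambda_c(M)$ be the critical infection rate of the contact process on $\mathbb Z$ with range $M$. Bramson, Durrett and Swindle showed that $\lambda_c(M)-1$ has order $M^{-2/3}$. Mueller and Tribe showed that, on this scale and over bounded time intervals, the process is approximated by the KPP equation with branching noise. We prove that $M^{2/3}(\lambda_c(M)-1)$ converges to the critical parameter of this equation, that the survival probabilities converge, and that the equation dies out at its critical parameter. The proofs rest on a coming down from infinity estimate, which makes the Bezuidenhout–Grimmett construction uniform in $M$.

## 1. Introduction

### 1.1. Motivation

In the contact process on $\mathbb Z^d$ with range $M$, an infected site recovers at rate $1$. At total rate $\lambda$ it also sends the infection to a uniformly chosen other site within distance $M$. Let $\lambda_c(M)$ be the critical value for survival from one infected site.

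As $M\to\infty$ the process resembles a branching process, and $\lambda_c(M)\to1$. Bramson, Durrett and Swindle [BDS89] proved that $\lambda_c(M)-1$ has order $M^{-2/3}$ if $d=1$, order $M^{-2}\log M$ if $d=2$, and order $M^{-d}$ if $d\ge3$. Durrett and Perkins [DP99] found the asymptotic constant in every dimension $d\geq 2$. In those dimensions the scaling limit is a super-Brownian motion with drift, whose critical point is explicit.

In dimension one the interaction persists in the limit. Mueller and Tribe [MT95] proved that for $\lambda=1+\theta M^{-2/3}$ the rescaled density of infected sites converges to the solution of

$$
\partial_tu=\tfrac16\partial_x^2u+\theta u-u^2+\sqrt{2u}\,\dot W,\qquad t\ge0,\ x\in\mathbb R, \tag{1.1}
$$

where $\dot W$ is a space-time white noise. In [MT94] they proved that (1.1) has a phase transition at some $\theta_c\in(0,\infty)$. The supercritical phase has since been studied through its stationary laws [HT04] and its travelling waves [Tri96, Kli19].

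These results suggest that the missing constant is $\theta_c$; see the introduction of [DP99]. They do not imply it, because the limit theorem concerns bounded time intervals. They also leave the case $\theta=\theta_c$ undecided. This paper answers both questions:

- *Does $M^{2/3}(\lambda_c(M)-1)$ converge to $\theta_c$ in dimension one?*
- *Does the solution of (1.1) die out when $\theta=\theta_c$?*

To our knowledge, neither has been answered before.

### 1.2. Main results

From now on $d=1$. Let $\mathcal C_c^+$ be the set of non-negative, continuous, compactly supported functions on $\mathbb R$ that are not identically zero. Write $\mathbf P_g^\theta$ for the law of the non-negative solution of (1.1) started from $g\in\mathcal C_c^+$, and put

$$
s(\theta,g):=\mathbf P_g^\theta(u_t\ne0\text{ for all }t\geq 0).
$$

By [MT94], up to a linear change of variables, there is a $\theta_c\in(0,\infty)$ such that, for every $g\in\mathcal C_c^+$,

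$$
s(\theta,g)=0\ \text{ if }\theta<\theta_c,\qquad s(\theta,g)>0\ \text{ if }\theta>\theta_c. \tag{1.2}
$$

**Theorem 1.1.** *It holds that* $\displaystyle\lim_{M\to\infty}M^{2/3}(\lambda_c(M)-1)=\theta_c$.

To state the next result, we rescale the process. Put

$$
n:=M^{2/3},\qquad N:=\lceil n^2\rceil,\qquad \mathbb L:=N^{-1}\mathbb Z .
$$

Two sites $x,y\in\mathbb L$ are *neighbours* if $0<|x-y|\le M/N$. Note that $M/N\le n^{-1/2}$. For $\theta\geq 0$, let $\xi^A=(\xi^A_t)_{t\geq 0}$ be the contact process on $\mathbb L$ started from $A$, in which

- each infected site recovers at rate $n$;
- each infected site infects each of its neighbours at rate $(n+\theta)/(2M)$.

This is the range $M$ process with $\lambda=1+\theta/n$, sped up by the factor $n$. For $g\in\mathcal C_c^+$, let $B_g$ be the random set that contains each $x\in\mathbb L$ independently with probability $g(x)n/N$. Limits in $n$ are taken along $n=M^{2/3}$, $M\in\mathbb N$.

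**Theorem 1.2.** *Let $g\in\mathcal C_c^+$. For every $\theta\ge0$,*

$$
\lim_{n\to\infty}\mathbb P(\xi^{B_g}_t\neq\emptyset\text{ for all }t\geq 0)=s(\theta,g).
$$

*The function $\theta\mapsto s(\theta,g)$ is continuous on $[0,\infty)$. In particular $s(\theta_c,g)=0$, so the critical equation dies out almost surely.*

Let $\rho_M(\lambda)$ be the survival probability of the range $M$ process started from one site. By duality, it is also the density of the upper invariant measure.

**Theorem 1.3.** *For every $\theta\ge0$ and every $g\in\mathcal C_c^+$ with $\int g=1$, the two limits*

$$
\varrho(\theta):=\lim_{M\to\infty}M^{2/3}\rho_M(1+\theta M^{-2/3})=\lim_{\delta\downarrow0}\frac{s(\theta,\delta g)}{\delta}
$$

*exist and are equal. The function $\varrho$ is continuous, vanishes on $[0,\theta_c]$, and satisfies $\varrho(\theta)\ge\theta-\theta_c$.*

The three theorems are proved in Section 5.

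### 1.3. Perspectives

#### 1.3.1. Scope of the results

Theorem 1.1, together with [DP99], identifies the constant in the theorem of [BDS89] in every dimension. Our argument gives neither the numerical value of $\theta_c$ nor a rate of convergence.

#### 1.3.2. Coming down from infinity

Barnes, Mytnik and Sun [BMS24] and Hou and Sun [HS25] study Brownian particles that interact in pairs through their intersection local times. They bound the number of particles at positive times, however many there were initially. Their method is to pass to the dual process and to compare it with its linearization, which is a branching process. For (1.1), a bound of the same kind underlies the construction of the upper stationary law in [HT04].

We apply this idea to $\xi$, which is its own dual. A unit interval contains about $n^2$ sites. Even if all of them are infected, they leave on average only $O(n)$ descendants after one unit of time (Proposition 2.4). The useful measure of the size of a set is therefore

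$$
\operatorname{cap}(A):=\sum_{j\in\mathbb Z}\min\Big(1,\frac{|A\cap I_j|}{n}\Big),\qquad I_j:=[j-\tfrac12,j+\tfrac12].
$$

This *capacity* is increasing and subadditive in $A$.

#### 1.3.3. Proof strategy

Bezuidenhout and Grimmett [BG90] characterized survival of a fixed contact process by an event in a finite box; see also [Lig99, Section I.2]. Their argument counts the infected sites on the boundary of a box, and restarts the process from a fully infected interval. Both steps degenerate as $M\to\infty$.

We keep their scheme and change these two ingredients. Cardinality is replaced by capacity. A set of bounded capacity dies out with probability bounded below (Section 2). A set of large capacity regenerates, with high probability, a copy of $B_f$ for any prescribed $f$ (Section 3). The outcome is a criterion for survival that involves only one finite time, which does not depend on $M$ (Section 4). The limit theorem of [MT95] can then verify this criterion.

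The lower bound on $\lambda_c(M)$ also needs a mean-field inequality whose constant is independent of $M$. We obtain it by the submartingale method of Swart [Swa18].

## 2. Coming down from infinity

Fix $\Theta\ge1$. In Sections 2–4 we assume that $\theta\in[0,\Theta]$ and that $n$ is large. Unless stated otherwise, constants depend only on $\Theta$.

### 2.1. Preliminaries

We use the graphical representation. Each site carries death marks at rate $n$, and each ordered pair of neighbours carries arrows at rate $(n+\theta)/(2M)$. A *path* moves forward in time, jumps only along arrows, and meets no death mark. Then $\xi_t^A$ is the set of sites reached at time $t$ by paths from $A\times\{0\}$. Let $\mathcal F_t$ be generated by the initial set and the graphical representation up to time $t$.

We use additivity, monotonicity in $\theta$, the Harris inequality, the BK inequality [BG91], and the duality

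$$
\mathbb P(x\in\xi_t^A)=\mathbb P(\xi_t^{x}\cap A\ne\emptyset). \tag{2.1}
$$

Let $\omega$ be the random walk that jumps to a uniform neighbour at rate $n+\theta$. The expected number of paths from $(0,0)$ to time $t$ that have a given property is $e^{\theta t}$ times the probability that $\omega|_{[0,t]}$ has this property. We call this the *first moment formula*. Since the steps of $\omega$ are symmetric and at most $n^{-1/2}$, Doob's inequality gives

$$
\mathbb P\Big(\sup_{v\le t}|\omega_v|\ge r\Big)\le2e^{-\mu r+2t\mu^2},\qquad 0\le\mu\le\sqrt n. \tag{2.2}
$$

The *density* of $A\subset\mathbb L$ is

$$
D_A(x):=\frac{N}{2Mn}\,|\{y\in A:y\text{ is a neighbour of }x\}|,\qquad x\in\mathbb L,
$$

interpolated linearly between sites. Note that $\int D_A=|A|/n$. We quote two results on (1.1).

**(F1)** [MT95, Theorem 1]. Fix $\theta\geq 0$. Suppose that the sets $A_n$ lie in a fixed bounded interval and that $D_{A_n}\to g\in\mathcal C_c^+$ uniformly. If $t_n\to t$, then the density of $\xi^{A_n}_{t_n}$ converges in law, locally uniformly in space, to $u_t$ under $\mathbf P_g^\theta$.

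In [MT95] the parameter $n$ is an integer and the mesh is $n^{-2}$. Integrality plays no role there, and our mesh differs from theirs by a factor tending to $1$. Chernoff's bound and a union bound over $O(n^2)$ sites show that $D_{B_g}\to g$ uniformly, in probability. Hence (F1) applies with $A_n=B_g$.

**(F2)** (Dawson's Girsanov theorem; see [MT94] and [Per02, Section IV.1].) Equation (1.1) defines a Markov process on $\mathcal C_c^+\cup\{0\}$, with $0$ absorbing. On each interval $[0,T]$, its law is equivalent to that of the super-Brownian density $\partial_tu=\frac16\partial_x^2u+\sqrt{2u}\,\dot W$ with the same initial value. The Radon–Nikodym derivative is

$$
\exp\Big(\frac12\int_0^T\!\!\int(\theta-u)\sqrt{2u}\,dW-\frac14\int_0^T\!\!\int(\theta-u)^2u\,dx\,dt\Big).
$$

By (F2) and Scheffé's lemma,

$$
\theta\mapsto\mathbf P_g^\theta(u_T\ne0)\quad\text{is continuous for each }T<\infty. \tag{2.3}
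$$

### 2.2. Estimates uniform in the range

The next two lemmas are proved in Appendix A.

**Lemma 2.1.** *There are constants $C,c_0>0$ such that the following hold.*

*(i) For $0<t\le2$, $\mathbb P(\xi_t^0\ne\emptyset)\le C/(nt)$. For finite $A$, $\mathbb P(\xi_1^A=\emptyset)\ge e^{-C|A|/n}$.*

*(ii) For $t\in[1,2]$ and $r\ge0$, the probability that some path from $(0,0)$ to time $t$ reaches distance $r$ from the origin is at most $Ce^{-c_0r}/n$.*

**Lemma 2.2.** *For distinct sites $y,y'$, we have $\mathbb P(\xi_1^y\ne\emptyset,\ \xi_1^{y'}\ne\emptyset)\le C/n^2$.*

We first compare survival over bounded time intervals.

**Lemma 2.3.** *For fixed $\theta$, $g\in\mathcal C_c^+$ and $T>0$,*

$$
\limsup_{n\to\infty}\mathbb P(\xi_{T+1}^{B_g}\ne\emptyset)\le\mathbf P_g^\theta(u_T\ne0)\le\liminf_{n\to\infty}\mathbb P(\xi_T^{B_g}\ne\emptyset).
$$

*Proof.* The second inequality follows from (F1), because $\{u\neq0\}$ is open. For the first, write $\xi=\xi^{B_g}$. Lemma 2.1(i) gives, for every $r>0$,

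$$
\mathbb P(\xi_{T+1}\ne\emptyset)\le\mathbb E\Big[1\wedge C\int_{-r-1}^{r+1}D_{\xi_T}\Big]+\frac Cn\,\mathbb E\big|\xi_T\setminus[-r,r]\big|.
$$

By (F1), the first term has a limit that is at most $\mathbf P_g^\theta(u_T\ne0)$. By the first moment formula and (2.2), the second term tends to $0$ as $r\to\infty$, uniformly in $n$. ∎

**Proposition 2.4 (Coming down from infinity).** *There are constants $C,C_0$ such that, for every finite $A\subset\mathbb L$:*

*(i) $\mathbb E|\xi_t^A\cap I_j|\le Cn$ for all $t\ge1$ and $j\in\mathbb Z$;*

*(ii) $\mathbb E|\xi_1^A|\le Cn\operatorname{cap}(A)$;*

*(iii) $\mathbb P(\xi_2^A=\emptyset)\ge e^{-C_0\operatorname{cap}(A)}$.*

*Proof.* By (2.1) and Lemma 2.1(i), $\mathbb P(x\in\xi_t^A)\le C/n$ for $t\ge1$. Summing over the $N+1$ or fewer sites of $I_j$ gives (i).

By additivity, it suffices to prove (ii) for $A\subset I_j$. The first moment formula gives $\mathbb E|\xi_1^A|\le e^\Theta|A|$. On the other hand, (2.1) and Lemma 2.1(ii) give

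$$
\mathbb E|\xi_1^A|\le\sum_{x\in\mathbb L}\frac Cn e^{-c_0\operatorname{dist}(x,I_j)}\le C'n .
$$

The smaller of these two bounds yields (ii).

Finally, $\mathbb P(\xi_2^A=\emptyset)\ge\mathbb E\,e^{-C|\xi_1^A|/n}$ by Lemma 2.1(i). Jensen's inequality and (ii) give (iii). ∎

## 3. Regeneration

The first lemma turns a lower bound on the density into domination of a product measure. It and the second lemma are proved in Appendix B.

**Lemma 3.1.** *Let $J$ be a compact interval, let $h>0$, and let $g\in\mathcal C_c^+$ be supported in $J$ with $g\le h/25$. Suppose that $D_A\ge h$ on $J$. Consider the sites reached from $A$ at time $1/n$ by paths that stay within distance $1$ of $J$. This set can be coupled with $B_g$ so that it contains $B_g$ with probability $1-o(1)$, uniformly in $A$ and $\theta$.*

**Lemma 3.2.** *For every $g\in\mathcal C_c^+$, compact interval $J$ and $h>0$, we have $\mathbf P_g^0(u_1>h\text{ on }J)>0$.*

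Until the end of Section 4, fix an even function $f\in\mathcal C_c^+$, and an $a\geq 1$ such that $f$ is supported in $[-a,a]$. We say that $A$ *contains a patch at* $j\in\mathbb Z$ if

$$
D_A\ge25\|f\|_\infty\quad\text{on }[j-a,j+a].
$$

**Proposition 3.3.** *There are $R\in\mathbb N$ and $c>0$, depending only on $f$ and $\Theta$, such that the following holds for all large $n$ and all $A\subset I_0\cap\mathbb L$. With probability at least $c\min(1,|A|/n)$, the sites reached from $A$ at time $2-1/n$ by paths inside $[-R,R]$ contain a patch at $0$.*

*Proof.* In Steps 1 and 2 we take $\theta=0$.

*Step 1. One site produces a positive density with probability at least $c/n$.* Fix $g\in\mathcal C_c^+$ supported in $I_0$, and put $c_1:=\mathbf P_g^0(u_2\ne0)$. This is positive by (F2). Distributing the points of $B_g$ uniformly among $m$ groups writes $B_g$ as a union of $m$ sets, each with the law of $B_{g/m}$. Additivity and Lemma 2.3 therefore give

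$$
c_1\le\liminf_{n}\mathbb P(\xi_2^{B_g}\ne\emptyset)\le m\limsup_n\mathbb P(\xi_2^{B_{g/m}}\ne\emptyset)\le m\,\mathbf P^0_{g/m}(u_1\ne0).
$$

By Lemma 2.2, the probability that two distinct points of $B_{g/m}$ both have descendants at time $1$ is at most $C_g/m^2$. Fix $m$ so large that $C_g/m^2\le c_1/(4m)$.

Since $u_1$ is continuous, there is an $\eta\in(0,1)$ such that the following property of $u_1$ has $\mathbf P_{g/m}^0$-probability greater than $c_1/(2m)$:

$$
\text{it exceeds }\eta\text{ on some closed interval of length }2\eta\text{ inside }[-1/\eta,1/\eta]. \tag{3.1}
$$

This is an open condition. By (F1), for large $n$ the following event has probability at least $c_1/(4m)$: exactly one point $y\in B_{g/m}$ has descendants at time $1$, and the density of $\xi_1^y$ satisfies (3.1). As $\mathbb E|B_{g/m}|=O(n)$, there is a site $y\in I_0$ for which the density of $\xi_1^y$ satisfies (3.1) with probability at least $c/n$.

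By translation invariance, the following then holds for every site $y\in I_0$. With probability at least $c/n$, the density of $\xi_1^y$ exceeds $\eta$ on one of the finitely many intervals $J_i:=[i\eta,(i+1)\eta]$ that lie in $[-1/\eta-1,1/\eta+1]$.

*Step 2. One site produces a patch with probability at least $c/n$.* For each such $i$, choose $g_i\in\mathcal C_c^+$ supported in $J_i$ with $g_i\le\eta/25$. Apply Lemma 3.1 on the time interval $[1,1+1/n]$. Then apply (F1) and Lemma 3.2 to the process started from $B_{g_i}$ and run for time $1-2/n$. We obtain a constant $c_2>0$ such that

$$
\mathbb P(\xi^y_{2-1/n}\text{ contains a patch at }0)\ge2c_2/n,\qquad y\in I_0\cap\mathbb L .
$$

By monotonicity this holds for all $\theta\in[0,\Theta]$.

*Step 3. Conclusion.* Call $y$ *good* if the sites reached from $y$ at time $2-1/n$ by paths inside $[-R,R]$ contain a patch at $0$. By Step 2 and Lemma 2.1(ii), we can fix $R$ so that each $y\in I_0\cap\mathbb L$ is good with probability at least $c_2/n$.

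Passing to a subset of $A$, assume that $1\le|A|\le n$. Let $G$ be the number of good sites in $A$. A good site has descendants at time $1$, so Lemmas 2.1(i) and 2.2 give

$$
\mathbb EG^2\le C\frac{|A|}n+C\frac{|A|^2}{n^2}\le2C\frac{|A|}n .
$$

Hence $\mathbb P(G>0)\ge(\mathbb EG)^2/\mathbb EG^2\ge c|A|/n$. ∎

Let $(A_t)_{t\in\mathbb N}$ be finite random sets such that $A_t$ is $\mathcal F_t$-measurable. We say that there is a *success at* $(j,t)$ if the sites reached at time $t+2-1/n$ from $(A_t\cap I_j)\times\{t\}$, by paths inside $[j-R,j+R]$, contain a patch at $j$. This requires $A_t\cap I_j\neq\emptyset$.

**Corollary 3.4.** *There is a $c_f>0$, depending only on $f$ and $\Theta$, such that for all large $n$ and all $T,Q>0$,*

$$
\mathbb P\Big(\sum_{t\le T}\operatorname{cap}(A_t)\ge Q,\text{ and there is no success at any }(j,t)\text{ with }t\le T\Big)\le2e^{-c_fQ}.
$$

*Proof.* Given $\mathcal F_t$, the successes at $(j,t)$, for $j$ in one residue class modulo $2R+1$, are independent. One class carries at least a fraction $1/(2R+1)$ of $\operatorname{cap}(A_t)$. By Proposition 3.3, the conditional probability of no success at time $t$ is therefore at most $e^{-c'\operatorname{cap}(A_t)}$, where $c':=c/(2R+1)$.

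Successes at time $t$ are $\mathcal F_{t+2}$-measurable. By successive conditioning,

$$
\mathbb E\Big[\mathbf 1_{\{\text{no success at an even time }t\le T\}}\exp\Big(c'\sum_{t\le T,\ t\text{ even}}\operatorname{cap}(A_t)\Big)\Big]\le1 .
$$

The same holds for odd times. One of the two sums is at least $Q/2$, so Markov's inequality gives the claim with $c_f=c'/2$. ∎

## 4. A finite-time criterion for survival

This section proves the following result. The point is that $T_*$ does not depend on $n$ or $\theta$.

**Proposition 4.1.** *For every $\gamma>0$ there is an $\varepsilon=\varepsilon(\gamma,\Theta)>0$ with the following property. For every even $f\in\mathcal C_c^+$ there are $T_*,n_*<\infty$ such that, if $n\ge n_*$, $\theta\in[0,\Theta]$ and*

$$
\mathbb P(\xi_{T_*}^{B_f}\ne\emptyset)\ge1-\varepsilon, \tag{4.1}
$$

*then $\xi^A$ survives forever with probability at least $1-\gamma$, for every $A$ that contains a patch.*

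### 4.1. The truncated process

Write $\xi=\xi^{B_f}$. Let $L\ge a$ be an integer. Let $\zeta$ start from $B_f$ and follow the graphical representation, except that at each positive integer time all its particles outside $[-L,L]$ are removed. For $t\in\mathbb N$, $\zeta_{t-}$ is the state before the removal and $\zeta_t$ is the state after it. For $T\in\mathbb N$, put

$$
X_T^\pm:=\operatorname{cap}\big(\zeta_T\cap\pm[0,L]\big),\qquad Y_T^\pm:=\sum_{t=1}^T\operatorname{cap}\big(\zeta_{t-}\cap\pm(L,\infty)\big),
$$

and $Z_T:=X_T^++X_T^-+Y_T^++Y_T^-$. These variables increase when initial points or arrows are added, and when death marks are deleted.

**Lemma 4.2.** *Almost surely, $\mathbb P\big(\xi_{T+2}=\emptyset\mid(\zeta_t)_{t\le T},(\zeta_{t-})_{t\le T}\big)\ge e^{-C_0Z_T}$.*

*Proof.* Let $E_t$ be the set removed at time $t$, for $1\le t<T$, and let $E_T:=\zeta_{T-}$. By subadditivity, $\sum_{t\le T}\operatorname{cap}(E_t)\le Z_T$.

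Build $\zeta$ from a graphical representation $\mathcal H$, and let $\mathcal H'$ be an independent one. Define $\mathcal H''$ as follows. At site $x$ and time $v$, take the death marks and outgoing arrows from $\mathcal H$ if $v\le T$ and $x\in\zeta_{v-}$, and from $\mathcal H'$ otherwise. This choice is predictable, so $\mathcal H''$ is again a graphical representation, independent of $B_f$. It generates the same $\zeta$ on $[0,T]$. We may therefore build $\xi$ from $\mathcal H''$.

Consider an $\mathcal H''$-path from $B_f$ to time $T+2$. Regard $\zeta$ as empty after time $T$. The path can leave $\zeta$ only at a point of some $E_t\times\{t\}$. After it leaves for the last time, it is an $\mathcal H'$-path of duration at least $2$.

Thus $\xi_{T+2}=\emptyset$ if, for every $t\le T$, no $\mathcal H'$-path from $E_t\times\{t\}$ reaches time $t+2$. Since $\mathcal H'$ is independent of $\zeta$, the Harris inequality and Proposition 2.4(iii) bound the conditional probability of this event below by $\prod_te^{-C_0\operatorname{cap}(E_t)}$. ∎

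At integer times, $\operatorname{cap}(\zeta_t)\le2L+1$. By Proposition 2.4(iii), there is a constant $C_1\ge1$ such that

$$
\mathbb P(\zeta_{\bar T(L)}=\emptyset)\ge\tfrac12,\qquad\text{where }\bar T(L):=\lceil e^{C_1L}\rceil. \tag{4.2}
$$

Fix an integer $K\ge3$ with $c_0(K-2)\ge C_1+1$. It depends only on $\Theta$.

**Lemma 4.3.** *Let $t_0\in\mathbb N$ and $\varepsilon>0$. The following hold once $L$ exceeds a bound that depends only on $t_0,\varepsilon,f$ and $\Theta$.*

*(i) $\mathbb P(\zeta_{t_0}=\emptyset,\ \xi_{t_0+1}\ne\emptyset)\le\varepsilon$.*

*(ii) $\mathbb P(Y^+_{2t_0+2}>1)\le1/2$.*

*(iii) With probability at least $1-\varepsilon$, for every integer $1\le t\le\bar T(L)$, every site of $\zeta_{t-}$ is reached from $B_f$ by a path inside $[-(K-1)L,(K-1)L]$.*

*Proof.* Let $V$ be the number of particles removed up to time $2t_0+2$. By the first moment formula and (2.2), $\mathbb EV/n\to0$ as $L\to\infty$, uniformly in $n$ and $\theta$.

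On the event in (i), some particle removed by time $t_0$ has a descendant one unit of time later. By Lemma 2.1(i), this has probability at most $C\,\mathbb EV/n$. For (ii), use $Y^+_{2t_0+2}\le2V/n$ and Markov's inequality.

The event in (iii) can fail only if, for some integer $0\le t<\bar T(L)$, a path from $\zeta_t\times\{t\}$ to time $t+1$ travels distance $(K-2)L$. By Proposition 2.4(i), $\mathbb E|\zeta_t|\le C_fLn$. By Lemma 2.1(ii), the probability of failure is at most

$$
C_f'L\,\bar T(L)\,e^{-c_0(K-2)L}\le2C_f'Le^{-L}.\qquad∎
$$

### 4.2. Proof of Proposition 4.1

Let $\varepsilon>0$ be such that $\delta:=(3\varepsilon)^{1/4}\le1/4$. It will be fixed in Step 5.

*Step 1. Choice of $T_*$.* Choose $Q\ge1$ with $2e^{-c_fQ}\le\varepsilon$, and an integer $m\ge e^{4C_0Q}/\varepsilon$. Put $t_1:=1$. Given $t_k$, choose an integer $L_k\ge\max(t_k,a+1,R)$ for which Lemma 4.3 holds with $t_0=t_k$, and put $t_{k+1}:=\bar T(L_k)+2$. Let $T_*:=t_{m+1}$. None of these numbers depends on $n$ or $\theta$.

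Now assume (4.1), and let $\tau$ be the extinction time of $\xi$. For some $k\le m$,

$$
\mathbb P(t_k<\tau\le t_{k+1})\le1/m .
$$

From now on $t_0:=t_k$, $L:=L_k$ and $\bar T:=\bar T(L)$.

*Step 2. The boundary of the box has large capacity.* By (4.1) and Lemma 4.3(i), $\mathbb P(\zeta_{t_0}=\emptyset)\le2\varepsilon$. For integers $T\in[t_0,\bar T]$, Lemma 4.2 gives

$$
e^{-4C_0Q}\,\mathbb P(\zeta_{t_0}\ne\emptyset,\ Z_T\le4Q)\le\mathbb P(t_0<\tau\le T+2)\le1/m .
$$

Hence $\mathbb P(Z_T\le4Q)\le3\varepsilon=\delta^4$.

Put $p_T:=\mathbb P(X_T^+\le Q)$ and $q_T:=\mathbb P(Y_T^+\le Q)$. The Harris inequality and reflection symmetry give $p_T^2q_T^2\le\mathbb P(Z_T\le4Q)$. Thus

$$
p_Tq_T\le\delta^2,\qquad t_0\le T\le\bar T. \tag{4.3}
$$

If in addition $T\le2t_0+2$, then $q_T\ge1/2$ by Lemma 4.3(ii), and so $p_T\le2\delta^2\le\delta$. On the other hand, $p_{\bar T}\ge1/2>\delta$ by (4.2).

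Let $T_1+1$ be the first integer $T\ge t_0$ with $p_T>\delta$. Then $2t_0+2\le T_1<\bar T$, and by (4.3),

$$
p_T\le\delta\quad\text{for }t_0\le T\le T_1,\qquad q_{T_1+1}\le\delta. \tag{4.4}
$$

*Step 3. From one patch to the next.* Put $S:=T_1+2$ and $\ell:=KL$. Note that $\lfloor S/2\rfloor\ge t_0+2$. Start from any set that contains a patch at $0$, and use only paths inside $[-\ell,\ell]$. We claim that, for large $n$, each of the following events has probability at least $1-2\delta$.

- **(Top)** For a prescribed integer $d\in[\lfloor S/2\rfloor,S]$, there is a patch at time $d$ at some $j\in[0,L]$.
- **(Side)** At some integer time in $[1,2S]$, there is a patch at some $j\in[L,\ell]$.

By Lemma 3.1, at the cost of $\varepsilon$ in probability, we may restart from $B_f$ at time $1/n$. We measure the time of $\zeta$ from that moment. A success at $(j,t)$ then gives a patch at $j$ at the original time $t+2$.

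For (Top), apply Corollary 3.4 with $A_{d-2}=\zeta_{d-2}\cap[0,L]$ and all other $A_t$ empty. For (Side), apply it with $A_t=\zeta_{t-}\cap(L,\infty)$ for $t\le T_1+1$. By (4.4), in each case a success occurs with probability at least $1-\delta-\varepsilon$.

On the event of Lemma 4.3(iii), the success has $|j|\le(K-1)L$. Since $R\le L$, all paths involved stay in $[-\ell,\ell]$. The total probability of failure is at most $\delta+3\varepsilon\le2\delta$, which proves the claim. By symmetry, the same bound holds for the mirror images of (Top) and (Side).

*Step 4. Steering.* Put $H:=(6K+1)S$. Suppose that the initial set contains a patch at some $j\in[-\ell,\ell]$. We apply Step 3 repeatedly, each time to the patch just obtained, and restart at the stopping time at which it appears.

Use (Side) as long as the patch is to the left of $2\ell$. Each step moves it to the right by at least $L$ and at most $\ell$. After at most $3K$ steps, and at an integer time at most $6KS$, the patch lies in $[2\ell,3\ell]$.

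The time $d'$ that remains until $H$ is an integer in $[S,H]$. It is a sum of $\lceil d'/S\rceil\le6K+1$ integers from $[\lfloor S/2\rfloor,S]$. For each of these durations, use (Top) if the patch is at or to the left of $3\ell$, and its mirror image otherwise. The patch stays in $[2\ell,4\ell]$.

Carry out the mirror image of this procedure as well. We obtain an event of probability at least $1-4(9K+1)\delta$, determined by the initial set and the graphical representation in $[-5\ell,5\ell]\times[0,H]$. On this event, at time $H$ there are patches in both $3\ell+[-\ell,\ell]$ and $-3\ell+[-\ell,\ell]$.

*Step 5. Comparison with oriented percolation.* By translation, we may assume that $A$ contains a patch at $0$. For $i+k$ even, call $(i,k)$ *occupied* if $\xi^A_{kH}$ contains a patch in $3\ell i+[-\ell,\ell]$.

By Step 4, an occupied site $(i,k)$ makes both $(i\pm1,k+1)$ occupied, except with conditional probability $4(9K+1)\delta$. The space-time boxes used by $(i,k)$ and $(i',k)$ are disjoint if $|i-i'|\ge4$.

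The comparison theorem for finitely dependent oriented percolation [Dur95, Section 4] now gives a number $\gamma'>0$, depending only on $\gamma$, with the following property. If $4(9K+1)\delta\le\gamma'$, then with probability at least $1-\gamma$ there are occupied sites at every level. Since $K$ depends only on $\Theta$, this fixes $\varepsilon$ in terms of $\gamma$ and $\Theta$ alone. ∎

## 5. Passage to the limit: Proofs of Theorems 1.1, 1.2 and 1.3

We now display the parameter by writing $\mathbb P^\theta$.

**Proposition 5.1.** *Suppose that $\theta\geq 0$, $g\in\mathcal C_c^+$ and $s(\theta,g)>0$. For every $\gamma>0$ there are $\alpha>0$ and $T<\infty$ such that, for all $\theta'\ge0$ with $|\theta'-\theta|\le\alpha$,*

$$
\liminf_{n\to\infty}\mathbb P^{\theta'}(\xi^{B_g}\text{ survives})\ge\mathbf P_g^{\theta'}(u_T\ne0)-3\gamma .
$$

*Proof.* Take $\Theta=\theta+1$, and let $\varepsilon$ be given by Proposition 4.1. By the Markov property and Lévy's zero-one law, $s(\theta,u_t)\to1$ almost surely on the event of survival. This event has positive probability, so some $g_1\in\mathcal C_c^+$ satisfies $s(\theta,g_1)>1-\varepsilon$.

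Choose an even $f\in\mathcal C_c^+$ with $f\ge g_1$, and let $T_*$ be given by Proposition 4.1. By (2.3), there is an $\alpha\in(0,1)$ such that

$$
\mathbf P_{g_1}^{\theta'}(u_{T_*}\ne0)>1-\varepsilon\qquad\text{whenever }\theta'\geq 0\text{ and }|\theta'-\theta|\le\alpha .
$$

Fix such a $\theta'$. By Lemma 2.3 and monotonicity in the initial set, (4.1) holds at $\theta'$ for all large $n$. Hence the process survives from any patch with probability at least $1-\gamma$.

Choose $Q$ with $2e^{-c_fQ}\le\gamma$, and an odd integer $T$ with $(1-e^{-C_0Q})^{(T-1)/2}\le\gamma$. These choices do not depend on $\theta'$. Write $\xi=\xi^{B_g}$. By Proposition 2.4(iii),

$$
\mathbb P^{\theta'}\big(\xi_T\ne\emptyset,\ \operatorname{cap}(\xi_t)<Q\text{ for all }t=1,\dots,T\big)\le\gamma .
$$

Now apply Corollary 3.4 with $A_t=\xi_t$. With probability at least $\mathbb P^{\theta'}(\xi_T\ne\emptyset)-2\gamma$, the process contains a patch at one of the times $t+2-1/n$, $t\le T$. Apply the strong Markov property at the first such time, and then Lemma 2.3. ∎

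*Proof of Theorem 1.2.* Letting $T\to\infty$ in Lemma 2.3 gives

$$
\limsup_n\mathbb P^\theta(\xi^{B_g}\text{ survives})\le s(\theta,g).
$$

This proves convergence when $s(\theta,g)=0$. When $s(\theta,g)>0$, the matching lower bound follows from Proposition 5.1 with $\theta'=\theta$, on letting $\gamma\downarrow0$.

By (2.3), $s(\cdot,g)$ is an infimum of continuous functions, so it is upper semicontinuous. In particular, it is continuous at its zeros. Suppose that $s(\theta,g)>0$. Proposition 5.1 and the convergence just proved give $s(\theta',g)\ge\mathbf P_g^{\theta'}(u_T\ne0)-3\gamma$ for $\theta'$ near $\theta$. By (2.3),

$$
\liminf_{\theta'\to\theta}s(\theta',g)\ge s(\theta,g)-3\gamma .
$$

Since $\gamma$ is arbitrary, $s(\cdot,g)$ is continuous. It vanishes on $[0,\theta_c)$ and $\theta_c>0$, so $s(\theta_c,g)=0$. ∎

The remaining proofs use the following mean-field bound. Its proof, which adapts [Swa18], is in Appendix B.

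**Lemma 5.2.** *For every $M$ and all $\lambda>\lambda'>\lambda_c(M)$, we have $\rho_M(\lambda)\ge1-\lambda'/\lambda$.*

*Proof of Theorems 1.1 and 1.3.*

*Step 1. The limit $\varrho$.* Fix $\theta\in[0,\Theta]$ and $g\in\mathcal C_c^+$ with $\int g=1$. Write $\rho=\rho_M(1+\theta/n)$ and $B=B_{\delta g}$. Additivity, Bonferroni's inequality and Lemma 2.2 give

$$
\rho\,\mathbb E|B|-C\frac{(\mathbb E|B|)^2}{n^2}\le\mathbb P^\theta(\xi^B\text{ survives})\le\rho\,\mathbb E|B| .
$$

Since $\mathbb E|B|/n\to\delta$, Theorem 1.2 yields

$$
\frac{s(\theta,\delta g)}\delta\le\liminf_nn\rho\le\limsup_nn\rho\le\frac{s(\theta,\delta g)}\delta+C\delta .
$$

Let $\delta\downarrow0$. Both limits in Theorem 1.3 exist and agree, and the second is uniform in $\theta\in[0,\Theta]$. By Theorem 1.2 and (1.2), $\varrho$ is continuous, vanishes on $[0,\theta_c]$, and is positive on $(\theta_c,\infty)$.

*Step 2. The critical value.* If $\theta>\theta_c$, then $\rho_M(1+\theta/n)>0$ for all large $M$. Hence

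$$
\limsup_{M\to\infty} n(\lambda_c(M)-1)\le\theta_c .
$$

Conversely, suppose that $\lambda_c(M)<1+\theta'/n$ along a subsequence, for some $\theta'\ge0$. Along this subsequence, Lemma 5.2 gives

$$
\rho_M(1+\theta/n)\ge\frac{\theta-\theta'}{n+\theta},\qquad\theta>\theta'.
$$

Therefore

$$
\varrho(\theta)\ge\theta-\theta'\qquad\text{for all }\theta>\theta'. \tag{5.1}
$$

Since $\varrho$ vanishes on $[0,\theta_c]$, this forces $\theta'\ge\theta_c$. Thus $\liminf n(\lambda_c(M)-1)\ge\theta_c$, which proves Theorem 1.1.

By Theorem 1.1, (5.1) applies to every $\theta'>\theta_c$. Letting $\theta'\downarrow\theta_c$ gives $\varrho(\theta)\ge\theta-\theta_c$, which completes the proof of Theorem 1.3. ∎

## Appendix A. Proofs of Lemmas 2.1 and 2.2

*Proof of Lemma 2.1.* (i) The process $|\xi^A|$ is dominated by a branching process with birth rate $n+\theta$, death rate $n$ and $|A|$ independent ancestors. One ancestor has descendants at time $t\le2$ with probability

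$$
\frac{\theta}{n+\theta-ne^{-\theta t}}\le\frac C{nt}.
$$

For $\theta=0$ the left side is read as $1/(1+nt)$. Both claims follow.

(ii) By (i), we may assume that $r\ge1$. Let $J:=\lfloor\log_2n\rfloor$. Put $v_j:=t(1-2^{-j})$ for $0\le j\le J$, and $v_{J+1}:=t$. Let $c_0:=1-2^{-1/4}$ and $r_j:=c_0r2^{-j/4}$, so that $\sum_{j\le J}r_j<r$.

A path that reaches distance $r$ must, for some $j\le J$, move a distance at least $r_j$ from its position at time $v_j$ during $[v_j,v_{j+1}]$. This interval has length at most $2^{1-j}$. Apply the first moment formula and (2.2) with $\mu=2^{j/2}$. The expected number of paths up to time $v_{j+1}$ with such a displacement is at most $C\exp(-c_0r2^{j/4})$.

Given $\mathcal F_{v_{j+1}}$, each of these paths extends to time $t$ with probability at most $C2^j/n$. This follows from (i) if $j<J$, and it is trivial if $j=J$. The probability in question is therefore at most

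$$
\frac Cn\sum_{j\ge0}2^j\exp(-c_0r2^{j/4})\le\frac{C'}ne^{-c_0r}.\qquad∎
$$

*Proof of Lemma 2.2.* Take paths from $y$ and from $y'$ to time $1$. By the BK inequality and Lemma 2.1(i), the probability that there are two such paths which are disjoint during $[0,1/2]$ is at most $C/n^2$.

Otherwise the paths first meet at a time $v\le1/2$, when one of them uses an arrow $w\to z$ to jump onto the other. Up to exchanging $y$ and $y'$, there are then disjoint paths from $(y,0)$ to $(w,v)$ and from $(y',0)$ to $(z,v)$, and a path from $(z,v)$ to time $1$.

Let $P$ be the uniform kernel on neighbours, and let $p_v$ be the transition kernel of $\omega$. Integrate over the arrow, and use the BK inequality, the first moment formula and Lemma 2.1(i). The probability of the second case is at most

$$
2\int_0^{1/2}\sum_{w,z}e^{2\theta v}p_v(y,w)\,(n+\theta)P(w,z)\,p_v(y',z)\,\frac Cn\,dv\le C'\int_0^{1/2}(Pp_{2v})(y,y')\,dv .
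$$

Fourier inversion gives the standard bound $P^k(x,x')\le C/(M\sqrt k)$ for $k\ge1$. Averaging over a Poisson number of steps gives $(Pp_{2v})(y,y')\le C/(M\sqrt{nv})$. The last integral is thus at most $C/(M\sqrt n)=C/n^2$. ∎

## Appendix B. Proofs of Lemmas 3.1, 3.2 and 5.2

*Proof of Lemma 3.1.* Each site of $J$ has at least $h':=2Mnh/N\sim2h\sqrt n$ neighbours in $A$. Let $A'$ be the set of sites of $A$ with no death mark in $[0,1/n]$. Each site of $A$ belongs to $A'$ independently with probability $e^{-1}$. By Chernoff's bound and a union bound, with probability $1-o(1)$ every site of $J$ has at least $h'/4$ neighbours in $A'$. Condition on such an $A'$.

For a site $y\in J$, let $G_y$ be the event that, during $[1/(2n),1/n]$, there is an arrow from $A'$ to $y$ and there is no death mark at $y$. On $G_y$, the site $y$ is reached at time $1/n$ by a path of the required kind.

The events $G_y$ are conditionally independent. The conditional probability that $y$ has no death mark in this interval is smallest when $y\in A\setminus A'$. It then equals $e^{-1/2}/(1+e^{-1/2})>1/3$. Hence, for large $n$,

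$$
\mathbb P(G_y\mid A')\ge\frac13\Big(1-e^{-h'/(16M)}\Big)=\frac13\Big(1-e^{-hn/(8N)}\Big)\ge\frac{hn}{25N}\ge\frac{g(y)n}N.\qquad∎
$$

*Proof of Lemma 3.2.* By (F2), it suffices to prove the claim for super-Brownian motion. Its density at time $1$ is the sum of the points of a Poisson process on $\mathcal C_c^+$ with a finite intensity measure $\Pi$; this is the cluster representation [Per02, Section II.7].

For every $x$ we have $\int w(x)\,\Pi(dw)=\mathbb E u_1(x)>0$. So there is an $\eta_x>0$ such that the set

$$
\Gamma_x:=\{w:\ w>\eta_x\text{ on }(x-\eta_x,x+\eta_x)\}
$$

has positive $\Pi$-measure. Cover $J$ by finitely many of these intervals. With positive probability, each of the corresponding sets $\Gamma_x$ contains more than $h/\eta_x$ points of the Poisson process. On this event $u_1>h$ on $J$. ∎

*Proof of Lemma 5.2.* We work with the unscaled process on finite subsets of $\mathbb Z$, and write $\mathcal G_\lambda$ for its generator. Let $h(A)$ be the survival probability from $A$ at infection rate $\lambda'$, divided by $\rho_M(\lambda')>0$. Then $\mathcal G_{\lambda'}h=0$, $h(\emptyset)=0$ and $h(\{0\})=1$.

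By additivity, the increments

$$
\Delta_x^+:=h(A\cup\{x\})-h(A),\qquad\Delta_x^-:=h(A)-h(A\setminus\{x\})
$$

lie in $[0,1]$. Put $\kappa:=\log(\lambda/\lambda')$ and $F:=1-e^{-\kappa h}$. For $\Delta\in[0,1]$, convexity gives

$$
1-e^{-\kappa\Delta}\ge(1-e^{-\kappa})\Delta,\qquad e^{\kappa\Delta}-1\le(e^\kappa-1)\Delta .
$$

Let $b_x$ be the fraction of the neighbours of $x$ that belong to $A$. Since $\lambda(1-e^{-\kappa})=\lambda'(e^\kappa-1)$,

$$
\begin{aligned}
e^{\kappa h(A)}\mathcal G_\lambda F(A)&=\lambda\sum_{x\notin A}b_x\big(1-e^{-\kappa\Delta_x^+}\big)-\sum_{x\in A}\big(e^{\kappa\Delta_x^-}-1\big)\\
&\ge(e^\kappa-1)\Big(\lambda'\sum_{x\notin A}b_x\Delta_x^+-\sum_{x\in A}\Delta_x^-\Big)=(e^\kappa-1)\,\mathcal G_{\lambda'}h(A)=0 .
\end{aligned}
$$

The process with rate $\lambda$ does not explode, so $F$ evaluated along it is a bounded submartingale. As $F\le1$ and $F(\emptyset)=0$, the process started from $\{0\}$ is non-empty at any given time with probability at least $F(\{0\})=1-\lambda'/\lambda$. Let the time tend to infinity. ∎
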